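\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\wed}{{\textstyle\bigwedge}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Mat}{Mat}

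\title[Sharp H\"older continuity of the IDS]{Sharp H\"older continuity of the integrated density of states for quasi-periodic Jacobi block matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the integrated density of states of an analytic one-frequency Jacobi $d\times d$ block matrix is H\"older continuous with the endpoint exponent $1/(2\kappa)$ wherever $L_d>2\kappa\beta(\omega)$. Here $L_d$ is the $d$-th Lyapunov exponent, $\kappa$ is the acceleration, and $\beta(\omega)$ is the exponential rate of rational approximation of the frequency. This removes the loss in the exponent from a theorem of Han and Schlag, covers Liouville frequencies and singular blocks, and proves a conjecture of You. The arithmetic threshold is optimal for every $\kappa$. In particular, the integrated density of states of the almost Mathieu operator is $\frac12$-H\"older if $|\log\lambda|>2\beta(\omega)$, and is not H\"older if $|\log\lambda|<2\beta(\omega)$. The proof rests on a sharp bound for the Green's function at complex phases, valid for general analytic cocycles.
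\end{abstract}

\maketitle

\section{Introduction}

We consider the operators on $\ell^2(\Z,\C^d)$ given by
\begin{equation}\label{eq:H}
(H_{\omega,\theta}\Phi)_n=B_{n+1}(\theta)\Phi_{n+1}+B_n^{(*)}(\theta)\Phi_{n-1}+V_n(\theta)\Phi_n ,
\end{equation}
where $B_n(\theta)=B(\theta+n\omega)$, and likewise for $B^{(*)}$ and $V$. The $d\times d$ blocks $B,V$ are analytic on $\T_\delta=\{\theta\in\C/\Z:|\im\theta|\le\delta\}$, the block $V$ is Hermitian on $\T$, and $B^{(*)}(\theta)=B(\bar\theta)^*$. We assume $\det B\not\equiv0$, but allow $\det B$ to have zeros. The frequency $\omega$ is irrational, with continued fraction denominators $q_k$, and
\[
\beta=\beta(\omega):=\limsup_{k\to\infty}\frac{\log q_{k+1}}{q_k}.
\]
Diophantine frequencies have $\beta=0$.

If $H_{\omega,\theta}\Phi=E\Phi$, then the vectors $\Psi_n=(B_n\Phi_n,\Phi_{n-1})$ satisfy $\Psi_{n+1}=M_E(\theta+n\omega)\Psi_n$, with
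\begin{equation}\label{eq:M}
M_E=\begin{pmatrix}(E-V)B^{-1}&-B^{(*)}\\ B^{-1}&0\end{pmatrix}
=\begin{pmatrix}E-V&-I\\ I&0\end{pmatrix}\begin{pmatrix}B^{-1}&0\\0&B^{(*)}\end{pmatrix}.
\end{equation}
Let $L_1(E)\ge\dots\ge L_{2d}(E)$ be the Lyapunov exponents of this cocycle, and put $L^d=L_1+\dots+L_d$. Write $L^d_\eps(E)$ for the same sum for $M_E(\cdot+i\eps)$. We define the acceleration by
\begin{equation}\label{eq:kappa}
\kappa(E):=\lim_{\eps\to0^+}\frac{\cL(E,\eps)-\cL(E,0)}{2\pi\eps},\qquad
\cL(E,\eps):=L^d_\eps(E)+\int_\T\log|\det B(\theta+i\eps)|\,d\theta .
\end{equation}
At real energies with $L_d(E)>0$ this is a nonnegative integer. Finally, the integrated density of states (IDS) $\cN$ is the limit of the normalized eigenvalue counting functions of the restrictions $H_{\omega,\theta}|_{[0,n-1]}$. It is locally constant where $L_d>0$ and $\kappa=0$. Our main result is the following.

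\begin{theorem}\label{thm:main}
Let $E_0\in\R$ and $\kappa=\kappa(E_0)\ge1$, and suppose that
\begin{equation}\label{eq:hyp}
L_d(E_0)>2\kappa\,\beta(\omega).
\end{equation}
Then there is a constant $C$ such that, for all $E,E'$ in a neighborhood of $E_0$ in $\R$,
\[
|\cN(E)-\cN(E')|+|L^d(E)-L^d(E')|\le C|E-E'|^{\frac1{2\kappa}}.
\]
\end{theorem}

\begin{remark}
If $\det B$ has no zeros on $\T$ and has winding number zero, as for Schr\"odinger operators, then the integral in \eqref{eq:kappa} is constant for small $\eps$. In that case $\kappa$ is the acceleration $\kappa^d$ of $L^d_\eps$ used in \cite{HS3}. In general the integral has to be included: replacing $B$ by $e^{2\pi i\theta}B$ is a gauge transformation which preserves $\cN$ and $\kappa$, but changes $\kappa^d$ by $d$.
\end{remark}

Theorem~\ref{thm:main} follows from a statement about arbitrary analytic cocycles, which need be neither symplectic nor invertible. Let $C^\omega_\delta$ be the Banach space of continuous maps $\T_\delta\to\Mat(D,\C)$, $D\ge2$, which are holomorphic in the interior.

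\begin{theorem}\label{thm:cocycle}
Let $A^0\in C^\omega_\delta$ have Lyapunov exponents $L_1(A^0)>L_2(A^0)\ge-\infty$. Let $2\pi m$ be the jump at $\eps=0$ of the derivative of $\eps\mapsto L_1(A^0(\cdot+i\eps))$. If $m\ge1$ and
\[
L_1(A^0)-L_2(A^0)>2m\,\beta(\omega),
\]
then $|L_1(A)-L_1(A')|\le C\|A-A'\|^{1/m}$ for all $A,A'$ in a neighborhood of $A^0$.
\end{theorem}

The exponent in Theorem~\ref{thm:main} is optimal for every $\kappa$, by the recent examples of Ye and You \cite{YY}. We show that the threshold \eqref{eq:hyp} is optimal as well.

\begin{theorem}\label{thm:amo}
Let $d=1$, $B\equiv1$ and $V(\theta)=2\lambda\cos2\pi\theta$ with $\lambda>0$.
\begin{enumerate}
\item If $|\log\lambda|>2\beta(\omega)$, then $\cN$ is $\frac12$-H\"older on $\R$.
\item If $|\log\lambda|<2\beta(\omega)$, then $\cN$ is not H\"older continuous, with any exponent, at the top of the spectrum.
\end{enumerate}
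Moreover, let $k\ge1$ be an integer and $0<\mu<2kb<\infty$. Then there are a frequency with $\beta(\omega)=b$, an analytic Schr\"odinger operator, and an energy $E_0$ with $L_1(E_0)=\mu$ and $\kappa(E_0)=k$, such that $\cN$ is not H\"older continuous at $E_0$.
\end{theorem}

We do not decide the borderline case of equality in \eqref{eq:hyp}.

Let us recall what was known. For $d=1$, Goldstein and Schlag \cite{GS1} proved that the IDS is H\"older where the Lyapunov exponent is positive, under a strong Diophantine condition. In \cite{GS2} they obtained all exponents below $1/(2k)$ for trigonometric potentials of degree $k$. For H\"older continuity of the Lyapunov exponents of higher dimensional cocycles, see \cite{DK}. You \cite{Y} conjectured that for Diophantine Schr\"odinger operators the exponent is $1/(2\kappa)$. Han and Schlag reached every smaller exponent, first in the scalar case \cite{HS1}, and then in \cite{HS3} for \eqref{eq:H} with invertible $B$ and Diophantine $\omega$. The endpoint was obtained for type I operators, where $\kappa=1$, by Ge and Jitomirskaya \cite{GJ}, and earlier for the non-critical almost Mathieu operator \cite{AJ2,Av1}. Results at large coupling can be found in \cite{GYZ,CSZ,LWYZ}. Theorem~\ref{thm:main} with $\beta=0$ proves You's conjecture for all $\kappa$, without a largeness assumption.

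For $\beta>0$ and $d=1$, following \cite{YZ,HZ}, Han and Schlag \cite{HS2} proved H\"older continuity when $L_1>4\kappa\beta$. In the other direction, Avila, Last, Shamis and Zhou \cite{ALSZ} showed that it fails for the almost Mathieu operator when $|\log\lambda|<2\beta/3$. Theorem~\ref{thm:amo} locates the transition between these two ranges.

We now describe the proof. Instead of estimating the resolvent at $E+i\eta$, we keep the energy fixed and show that the Green's function at the phase $\theta+i\eps$ is $O(|\eps|^{-m})$, where $m=2\kappa$. A perturbation of size $\eta$ then cannot change the acceleration at heights $|\eps|\gg\eta^{1/m}$, which gives the exponent $1/m$. To obtain the bound with no loss, we prove that wherever the Green's function is as large as $|\eps|^{-m}$, it is locally very close to a function with at most $m$ poles. The maximum principle then passes from one scale to the next at the cost of a factor $1+o(1)$, and the product of these factors converges. In the absence of frequency resonances, the local pole count comes from a global zero count by shifting the box. This is the idea of \cite{HS3}. At resonant scales that argument is not available, and we use an approximate periodicity instead. We also rely on Avila's global theory \cite{Av2}, in the form given in \cite{AJS}.

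Section~\ref{sec:pre} contains preliminaries and states the bound on the Green's function. Section~\ref{sec:global} proves it with a non-sharp power, and Section~\ref{sec:local} gives the local pole count. Theorems~\ref{thm:cocycle}, \ref{thm:main} and \ref{thm:amo} are proved in Sections~\ref{sec:cocycle}, \ref{sec:block} and \ref{sec:amo}, respectively.

\section{Lyapunov exponents, domination, and the Green's function}\label{sec:pre}

For $A\in C^\omega_\delta$ and integers $x\le y$ we write
\[
A_n(\theta)=A(\theta+(n-1)\omega)\cdots A(\theta),\qquad A_{[x,y]}(\theta)=A_{y-x}(\theta+x\omega).
\]
The Lyapunov exponents are $L_j(A)=\lim\frac1n\int_\T\log\sigma_j(A_n)$, where $\sigma_j$ is the $j$-th singular value, and $L_{j,\eps}(A):=L_j(A(\cdot+i\eps))$. We write $\|x\|_\T=\dist(x,\Z)$.

\subsection{Domination}
We say that $A$ is \emph{dominated} on the line $\im\theta=\eps$ if over this line there is a continuous invariant splitting of $\C^D$ into an unstable line and a stable hyperplane, such that some $A_n$ stretches the former strictly more than any vector of the latter. Domination is an open condition. The splitting depends continuously on the cocycle and holomorphically on $\theta$. Moreover, $L_{1,\eps}(A)$ is then locally Lipschitz in $A$, and locally affine in $\eps$ with slope in $2\pi\Z$. See \cite{R,AJS} for these facts.

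\begin{theorem}[{\cite[Theorems 1.2, 1.3, 1.5]{AJS}}]\label{thm:AJS}
The exponents $L_j(A)\in[-\infty,\infty)$ are continuous in $A$. If $L_1(A)>-\infty$, then $\eps\mapsto L_{1,\eps}(A)$ is convex and piecewise affine. If $L_{1,\eps}(A)>L_{2,\eps}(A)$, then $A$ is dominated on the line $\im\theta=\eps$ if and only if this function is affine near $\eps$.
\end{theorem}

We also use the consequence of unique ergodicity that $\limsup\frac1n\log\|A_n(\theta)\|\le L_1(A)$ uniformly in $\theta\in\T$, see \cite{F}.

\subsection{The setting}
Until the end of Section~\ref{sec:cocycle}, $A^0$ and $m$ are as in Theorem~\ref{thm:cocycle}. By Theorem~\ref{thm:AJS}, $m$ is an integer. Multiplying $A^0$ by a positive constant, we may assume that
\begin{equation}\label{eq:norm}
L:=L_1(A^0)>m\beta,\qquad L_1(A^0)+L_2(A^0)<0 .
\end{equation}
Take $\eps_0>0$ so small that $L_{1,\eps}(A^0)$ is affine on $[0,3\eps_0]$ and on $[-3\eps_0,0]$, and that $L_{1,\eps}(A^0)>0>L_{1,\eps}(A^0)+L_{2,\eps}(A^0)$ on both intervals. Let $\cU$ be a small ball about $A^0$; we will shrink it finitely many times. For $A\in\cU$, $n\ge0$ and $|\im\theta|=|\eps|\le2\eps_0$ we have, with a constant $C_1\ge2$,
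\begin{equation}\label{eq:C1}
L_{1,\eps}(A)>0,\qquad \|A(\theta)\|\le C_1,\qquad \|\wed^2A_n(\theta)\|\le C_1 .
\end{equation}
In addition, for each $\tau>0$ there is $C_\tau$ such that
\begin{equation}\label{eq:upper}
\log\|A_n(\theta)\|\le(L+\tau)n+C_\tau\qquad(n\ge0)
\end{equation}
whenever $\|A-A^0\|$ and $|\im\theta|$ are small enough.

For $\eps_0\le|\eps|\le2\eps_0$, each $A\in\cU$ is dominated and $L_{1,\eps}(A)$ has the same slope as $L_{1,\eps}(A^0)$. Hence the set $\cE(A)\subset(-\eps_0,\eps_0)$ of corners of $L_{1,\eps}(A)$ is nonempty and has at most $m$ points. It shrinks to $\{0\}$ as $A\to A^0$. Put
\[
\varrho(\theta):=\dist(\im\theta,\cE(A)).
\]
By Theorem~\ref{thm:AJS}, $A$ is dominated wherever $\varrho>0$. Constants $c,C$ depend only on $A^0$ and $\omega$.

\subsection{The Green's function}
Let $\varrho(\theta)>0$. For $x\in\Z$, choose a column vector $u_x$ spanning the unstable line at $\theta+x\omega$ and a row vector $s_x$ annihilating the stable hyperplane there, such that
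\[
u_y=A_{[x,y]}u_x,\qquad s_x=s_yA_{[x,y]},\qquad s_xu_x=1 .
\]
The rank one matrices
\[
Q(x,y)=Q(\theta;x,y):=u_xs_y\qquad(x,y\in\Z)
\]
do not depend on this choice. They are holomorphic in $\theta$ and satisfy $Q(\theta;x+1,y+1)=Q(\theta+\omega;x,y)$. Since $L_{1,\eps}(A)>0$, unique ergodicity shows that $Q(0,n)$ decays exponentially as $n\to+\infty$, locally uniformly in $A$ and $\theta$.

\begin{lemma}\label{lem:Q}
For $x\le y$ we have $\|Q(x,y)\|\,\|Q(y,x)\|\ge1$ and
\begin{equation}\label{eq:Q}
\|A_{[x,y]}-Q(y,x)\|\le C_1\|Q(x,y)\| .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $|u_x||s_x|\ge1$. For $\xi\in\C^D$, the vector $A_{[x,y]}\xi-u_ys_x\xi$ is the contraction of $s_y$ with $u_y\wedge A_{[x,y]}\xi=(\wed^2A_{[x,y]})(u_x\wedge\xi)$. By \eqref{eq:C1}, its norm is at most $C_1|s_y||u_x||\xi|$.
\end{proof}

The operator $(\cT\xi)_x=\xi_x-A(\theta+(x-1)\omega)\xi_{x-1}$ has the Green's function
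\begin{equation}\label{eq:G}
G(x,y)=\begin{cases}A_{[y,x]}-Q(x,y),&x\ge y,\\ -Q(x,y),&x<y.\end{cases}
\end{equation}
By \eqref{eq:Q}, it is controlled by the $Q(x,y)$ with $x\le y$. The main estimate of the paper is as follows.

\begin{theorem}\label{thm:green}
Assume \eqref{eq:norm}. If $\cU$ is small enough, then for all $A\in\cU$, $n\ge0$ and $|\im\theta|\le\eps_0$ with $\varrho(\theta)>0$,
\[
\|Q(\theta;0,n)\|\le C\varrho(\theta)^{-m}.
\]
\end{theorem}

We will repeatedly use the following observation. Given a family of discs of total diameter less than $t$, a center, and an interval of radii of length $t$, some circle with this center and radius in this interval misses all of the discs.

\section{Global zero count and a polynomial bound}\label{sec:global}

\subsection{The zero count}
Over the four lines $\im\theta=\pm\eps_0,\pm2\eps_0$, the directions of $u_0$ and $s_0$ for $A^0$ trace out smooth curves in complex projective space. A generic complex hyperplane misses such curves. So there are a row $w$ and a column $v$ such that $wu_0$ and $s_0v$ do not vanish on these lines. Fix a small ball $\cW\subset\Mat(D,\C)$ about $vw$. Then $|s_0Wu_N|\ge c|s_0||u_N|$ on the four lines, for all $W\in\cW$, $A\in\cU$ and $N\ge0$. Define
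\[
f_N(\theta):=\tr(WA_N(\theta)).
\]

\begin{lemma}\label{lem:zeros}
As $A\to A^0$ and $N\to\infty$, uniformly in $W\in\cW$, we have $\log|f_N(\theta)|=NL_{1,\im\theta}(A^0)+o(N)$ on the four lines. Moreover, $f_N$ has at most $mN+o(N)$ zeros in $\T_{\eps_0}$.
\end{lemma}

\begin{proof}
By \eqref{eq:Q}, $f_N=s_0Wu_N+o(1)$ on these lines, so $\log|f_N|=\log(|u_N|/|u_0|)+O(1)$. This is a Birkhoff sum of a continuous function which depends continuously on $A$, and the first claim follows. The function $J(\eps)=\int_\T\log|f_N(x+i\eps)|\,dx$ is convex, and each zero raises its slope by $2\pi$. The number of zeros in $\T_{\eps_0}$ is therefore at most
\[
\frac{J(2\eps_0)-J(\eps_0)+J(-2\eps_0)-J(-\eps_0)}{2\pi\eps_0}=mN+o(N).\qedhere
\]
\end{proof}

\subsection{A large deviation estimate}
We average over shifts as in \cite{BG,GS1}, keeping track of the constant in front of $\beta$. We need the following bound \cite[Lemma 9.7]{AJ1}. If $q=q_k$, $x\in\R$, and $j_0$ minimizes $\|x-j\omega\|_\T$ over $0\le j<q$, then
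\begin{equation}\label{eq:sine}
\Big|\sum_{0\le j<q,\ j\ne j_0}\log|2\sin\pi(x-j\omega)|\Big|\le C\log q .
\end{equation}

\begin{lemma}\label{lem:LDT}
Let $q=q_k$, let $p\le q_{k+1}$ be a positive multiple of $q$, and let $n\ge p$ and $0<\rho<1$. Suppose that
\[
\gamma:=\frac1p\log\frac1\rho+\Big(\frac1q-\frac1p\Big)\log(4q_{k+1})\le\beta+1 .
\]
Then there is a set $Z\subset\C/\Z$ of at most $Cn^2$ points such that $\dist(\theta,Z)\ge\rho$ implies
\[
\log\|A_n(\theta)\|\ge(L-m\gamma-o(1))\,n-Cp .
\]
Here $o(1)\to0$ as $A\to A^0$, $\im\theta\to0$ and $k\to\infty$, uniformly in the other parameters.
\end{lemma}

\begin{proof}
Let $S(\theta)=\frac1p\sum_{j=0}^{p-1}\log|2\sin\pi(\theta-j\omega)|$, and split the sum into $p/q$ blocks of length $q$. By \eqref{eq:sine}, $S\le o(1)$ on $\T$. The maximum principle in each half-cylinder gives
\begin{equation}\label{eq:Sup}
S(\theta)\le\pi|\im\theta|+o(1).
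\end{equation}
For a lower bound, note that $|2\sin\pi\theta|\ge\max(|2\sin\pi\re\theta|,\dist(\theta,\Z))$. The points $j\omega$, $0\le j<p$, are $1/(2q_{k+1})$-separated. So of the $p/q$ terms omitted in \eqref{eq:sine}, all but at most one are at least $-\log(4q_{k+1})$. Hence
\begin{equation}\label{eq:Slow}
S(\theta)\ge-\gamma-o(1)\qquad\text{if }\dist(\theta-j\omega,\Z)\ge\rho\text{ for }0\le j<p .
\end{equation}

Fix $W\in\cW$, put $N=n+p$, and let $\zeta$ run over the zeros of $f_N$ in $\T_{\eps_0}$. The function
\[
g(\theta)=\frac1p\sum_{j=0}^{p-1}\log|f_N(\theta-j\omega)|-\sum_\zeta S(\theta-\zeta)
\]
is harmonic on $\T_{\eps_0}$. By Lemma~\ref{lem:zeros} and \eqref{eq:Sup}, on the lines $\im\theta=\pm\eps_0$ it is bounded below by the constants
\[
g_\pm=NL_{1,\pm\eps_0}(A^0)-\pi\sum_\zeta(\eps_0\mp\im\zeta)-o(N).
\]
Both are $O(N)$, and
\[
\tfrac12(g_++g_-)=N(L+\pi m\eps_0)-\pi\eps_0\#\{\zeta\}-o(N)\ge NL-o(N).
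\]
Comparing $g$ with an affine function of $\im\theta$, we find $g(\theta)\ge NL-o(N)$ as $\im\theta\to0$.

Let $Z=\{\zeta+j\omega:0\le j<p\}$. If $\dist(\theta,Z)\ge\rho$, then by \eqref{eq:Slow} some $0\le j<p$ satisfies $\log|f_N(\theta-j\omega)|\ge N(L-m\gamma-o(1))$. It remains to note that $|f_N(\theta-j\omega)|\le CC_1^p\|A_n(\theta)\|$.
\end{proof}

\subsection{The polynomial bound}
Set $\nu=(L-m\beta)/2>0$. The growth rate furnished by Lemma~\ref{lem:LDT} can be much smaller than $L$, which rules out a direct use of the avalanche principle. We use instead a quantitative form of the argument of Bochi and Gourmelon \cite{BoG}.

\begin{lemma}\label{lem:angle}
Let $\varrho(\theta)>0$ and let $n_0$ be large. Suppose that $\|A_{[a,b]}(\theta)\|\ge e^{\nu(b-a)}$ whenever $a\le0\le b$ and $b-a\ge n_0$. Then
\[
\|Q(0,0)\|\le e^{Cn_0},\qquad |u_n|\ge e^{\nu n-Cn_0}|u_0|\quad(n\ge0).
\]
\end{lemma}

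\begin{proof}
Put $\hat u=u_0/|u_0|$, $\hat s=s_0/|s_0|$ and $Y_j=A_{[0,j]}$. Let the unit row $\hat s^j$ be a top right singular vector of $Y_j$. By \eqref{eq:C1}, $\sigma_2(Y_j)\le C_1/\|Y_j\|$, so $Y_{j+1}$ has norm at most $C/\|Y_j\|$ on $\ker\hat s^j$. Since $|Y_{j+1}\xi|\ge\|Y_{j+1}\||\hat s^{j+1}\xi|$ for all $\xi$, the projective distance from $\hat s^j$ to $\hat s^{j+1}$ is at most $C/(\|Y_j\|\|Y_{j+1}\|)$. By \eqref{eq:Q}, $\hat s^j\to\hat s$ projectively.

Let $\Theta=C_1^{n_0}$, and let $b$ be the last index with $\|Y_b\|\le\Theta$. Then $n_0\le b\le Cn_0$, and $\|Y_j\|\ge\max(\Theta/C_1,e^{\nu j})$ for $j\ge b$. Summing the distances, we get
\begin{equation}\label{eq:sj}
\dist(\hat s^j,\hat s)\le Cn_0\Theta^{-2}\qquad(j\ge b).
\end{equation}
Thus $A_{[0,b]}=\xi\hat s+O(n_0/\Theta)$ for a column $\xi$ with $|\xi|\le\Theta$. The same argument for the adjoints gives $a\le-n_0$ and a row $\xi'$ with $|\xi'|\le\Theta$ such that $A_{[a,0]}=\hat u\xi'+O(n_0/\Theta)$. Multiplying,
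\[
e^{2\nu n_0}\le\|A_{[a,b]}\|\le\Theta^2|\hat s\hat u|+Cn_0 .
\]
So $|\hat s\hat u|\ge\frac12e^{2\nu n_0}\Theta^{-2}$, which bounds $\|Q(0,0)\|=1/|\hat s\hat u|$. For $n\ge b$, \eqref{eq:sj} now yields $|Y_n\hat u|\ge\|Y_n\||\hat s^n\hat u|\ge e^{\nu n}\Theta^{-2}$. For $n<b$ we use $|u_n|\ge C_1^{-b}|u_b|$.
\end{proof}

\begin{proposition}\label{prop:poly}
There are $C_0,r_0>0$ such that, if $\cU$ is small enough,
\[
\|Q(\theta;x,y)\|\le\varrho(\theta)^{-C_0}e^{-\nu(y-x)}\qquad\text{for }A\in\cU,\quad 0<\varrho(\theta)\le r_0,\quad x\le y .
\]
\end{proposition}

\begin{proof}
Fix a small $\tau>0$. For large $n$, choose $k$ with $q_k\le\tau n<q_{k+1}$, and let $p\in[\tau n/2,\tau n]$ be a multiple of $q_k$. With $\rho=e^{-\tau p}$ we have $\gamma\le\beta+2\tau$ in Lemma~\ref{lem:LDT}. So if $\tau$, $\cU$ and $|\im\theta|$ are small, then $\|A_n(\theta)\|\ge e^{\nu n}$ outside $Cn^2$ discs of radius $e^{-\tau^2n/2}$.

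Let $r=\varrho(\theta_0)$ be small, and let $n_0=\lceil C\log(1/r)\rceil$ with $C$ large. The translates of the above discs by $j\omega$, for $0\le j\le n$ and $n\ge n_0$, have total diameter less than $r/4$. Hence Lemma~\ref{lem:angle} applies at each point of some circle about $\theta_0$ of radius at most $r/2$. As $Q$ is holomorphic inside the circle, the maximum principle gives $\|Q(\theta_0;0,0)\|\le r^{-C}$.

This proves $\|Q(0,0)\|\le\varrho^{-C}$ wherever $\varrho$ is small. On the same circle we therefore have
\[
\|Q(0,n)\|=\|Q(n,n)\|\,|u_0|/|u_n|\le r^{-C}e^{-\nu n},
\]
and a second application of the maximum principle concludes the proof.
\end{proof}

\section{Analysis of local poles}\label{sec:local}

Let $\theta_0$ be a point with $r:=\varrho(\theta_0)>0$, and put
\[
\ell=\log(1/r),\qquad T=e^{\sqrt\ell},\qquad R=rT^{2m+3}.
\]
Let $\cD_t$ be the closed disc of radius $t$ about $\theta_0$, write $\|g\|_t=\max_{\cD_t}\|g\|$, and define
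\[
\cG:=\{\theta\in\cD_R:\varrho(\theta)\ge r/T\}.
\]
All asymptotic notation refers to the limit $A\to A^0$, $r\to0$. It is uniform in $\theta_0$, and in lattice sites ranging over $[-C\ell,C\ell]$ for any fixed $C$. In this limit $\im\theta_0\to0$, so by \eqref{eq:upper},
\begin{equation}\label{eq:upper2}
\log\|A_{[x,y]}\|_{1/T}\le L(y-x)+o(\ell).
\end{equation}
The aim of the section is the following statement.

\begin{proposition}\label{prop:model}
Let $n\ge0$, and suppose that $F(\theta):=Q(\theta;0,n)$ satisfies $\|F(\theta_0)\|\ge r^{-m}$. If $\cU$ and $r$ are small enough, then there are a monic polynomial $P$ of degree $m$, with zeros in $\cD_{2R}$, and a matrix function $\widetilde F$, holomorphic near $\cD_R$, such that
\[
\|\widetilde F\|_R\le e^{C\ell},\qquad \|PF-\widetilde F\|\le e^{-c\ell}\quad\text{on }\cG .
\]
\end{proposition}

We begin with an elementary Remez-type lemma.

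\begin{lemma}\label{lem:remez}
Let $g$ be a holomorphic matrix function with $\|g\|_{1/T}\le e^{O(\ell)}$ and $\|g\|_r\ge e^{-O(\ell)}$. Then $\|g\|_{6R}\le e^{o(\ell)}\|g\|_r$. Moreover, $\|g(\theta)\|\ge e^{-o(\ell)}\|g\|_r$ for all $\theta\in\cD_{6R}$ outside $O(1)$ discs of radius $r/T^2$, which we call the exceptional discs of $g$.
\end{lemma}

\begin{proof}
We have $RT=e^{-\ell+o(\ell)}$. By Cauchy's estimates, a Taylor polynomial of degree $O(1)$ approximates $g$ on $\cD_{6R}$ to within $e^{-\ell}\|g\|_r$. Write an entry of this polynomial as $a\prod_j(z-z_j)$, with $z=(\theta-\theta_0)/r$. Its maximum over $|z|\le1$ is comparable to $|a|\prod_j(1+|z_j|)$. For $|z|\le6R/r$, the ratio $|z-z_j|/(1+|z_j|)$ is at most $T^{O(1)}$, and it is at least $T^{-O(1)}$ if $|z-z_j|\ge T^{-2}$. Since $T=e^{o(\ell)}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
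It suffices to find a scalar function $f$ and a matrix function $F_0$, both holomorphic and bounded by $e^{O(\ell)}$ on $\cD_{1/T}$, such that
\begin{gather}
\|f\|_r\ge e^{-O(\ell)}\quad\text{and}\quad f\text{ has at most $m$ zeros in }\cD_{2R},\label{eq:goal1}\\
\|fF-F_0\|\le e^{(m-c)\ell}\|f\|_r\quad\text{on }\cG.\label{eq:goal2}
\end{gather}
Indeed, let the zeros of $P$ be those of $f$ in $\cD_{2R}$, supplemented by copies of $\theta_0$. Apply the maximum principle to $P/f$ on a circle of radius between $R$ and $2R$ which misses the exceptional discs of $f$. This gives $\|P/f\|_R\le e^{-m\ell+o(\ell)}/\|f\|_r$, and we can take $\widetilde F=F_0P/f$.

Let $C_2=C_0+1$ and $K=(2C_2+1)/\nu$. Consider the points $\theta\in\cD_{2R}$ with $\varrho(\theta)\ge r/T^2$. There Proposition~\ref{prop:poly} gives
\begin{equation}\label{eq:crude}
\|Q(x,y)\|\le e^{C_2\ell}\quad(x\le y),\qquad \|Q(x,y)\|\le e^{-(C_2+1)\ell}\quad(y-x\ge K\ell).
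\end{equation}
In particular $n<K\ell$. By Lemma~\ref{lem:Q}, at the same points,
\begin{equation}\label{eq:long}
|u_y||s_x|\ge1,\qquad A_{[x,y]}=u_ys_x+O\big(e^{-(C_2+1)\ell}|u_y||s_x|\big)\qquad(y-x\ge K\ell).
\end{equation}
Any product $A_{[x,y]}$ is a factor of such a long one, so $\|A_{[x,y]}(\theta_0)\|\ge e^{-O(\ell)}$. Thus Lemma~\ref{lem:remez} applies to all of them. Put $N=\lceil4(m+1)K\ell\rceil$. There are two cases.

\medskip
\noindent\textbf{Case 1.} $\|j\omega\|_\T>4R$ for $1\le j\le N$. (If $\beta=0$, only this case occurs.)
\smallskip

Call an integer $a$ admissible if $a\le-K\ell$ and $b:=a+N\ge2K\ell$. There are at least $N-3K\ell-1$ admissible integers. For any matrix $X\ne0$, the set of $W\in\cW$ with $|\tr(WX)|<\|X\|/\ell$ has measure $O(\ell^{-2})$. So we can choose $W\in\cW$ such that
\[
\|\tr(WA_{[a,b]})\|_r\ge\ell^{-1}\|A_{[a,b]}\|_r\qquad\text{for all admissible }a .
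\]
The discs $\cD_{2R}+a\omega$ are disjoint, and $(m+1)(N-3K\ell-1)\ge(m+\frac14)N-m-1$. By Lemma~\ref{lem:zeros}, one of these discs contains at most $m$ zeros of $f_N$. For the corresponding $a$, set
\[
f=\tr(WA_{[a,b]}),\qquad F_0=A_{[a,0]}WA_{[n,b]} .
\]
Then \eqref{eq:goal1} holds. By \eqref{eq:long}, both $fF$ and $F_0$ agree on $\cG$ with $(s_aWu_b)F$, up to an error
\[
Ce^{-(C_2+1)\ell}\|F\||u_b||s_a|\le Ce^{-\ell}\|A_{[a,b]}\|_R\le e^{-\ell+o(\ell)}\|f\|_r .
\]
This proves \eqref{eq:goal2}.

\medskip
\noindent\textbf{Case 2.} $\|j\omega\|_\T\le4R$ for some $1\le j\le N$.
\smallskip

Then there is a denominator $q=q_k\le N$ with $1/(2q_{k+1})<\|q\omega\|_\T\le4R$. It follows that $\ell\le(\beta+o(1))q$. So $q$ is comparable to $\ell$, and by \eqref{eq:norm},
\begin{equation}\label{eq:Lambda0}
\Lambda_0:=Lq-m\ell\ge c\ell .
\end{equation}
In what follows, $\approx$ and $\lessapprox$ denote equality and inequality up to $o(\ell)$. Define
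\[
\phi(x,y)=\log\|A_{[x,y]}\|_r\quad(x\le y),\qquad \psi(x,y)=\max_{\cG}\log\|Q(x,y)\|\quad(x,y\in\Z).
\]
By \eqref{eq:Q}, \eqref{eq:upper2} and Lemma~\ref{lem:remez},
\begin{equation}\label{eq:psiphi}
\psi(y,x)\lessapprox\max\big(\phi(x,y),\psi(x,y)\big),\qquad \phi(x,y)\lessapprox L(y-x)\qquad(x\le y).
\end{equation}

\emph{Step 1: approximate periodicity.} Let $a,b=O(\ell)$ be such that $x,y\in[a+K\ell,b-K\ell]$. We claim that
\begin{equation}\label{eq:split}
\psi(x,y)\approx\phi(a,x)+\phi(y,b)-\phi(a,b).
\end{equation}
Wherever \eqref{eq:long} holds, we have
\[
\|Q(x,y)\|=\frac{|u_x||s_a|\cdot|u_b||s_y|}{|u_b||s_a|}=(1+o(1))\frac{\|A_{[a,x]}\|\,\|A_{[y,b]}\|}{\|A_{[a,b]}\|}.
\]
The lower bound in \eqref{eq:split} follows by evaluating at a point of $\cD_{r/2}\subset\cG$ outside the exceptional discs of these three products. For the upper bound, surround a given point of $\cG$ by a circle of radius at most $r/(2T)$ which misses the exceptional discs of $A_{[a,b]}$, and apply the maximum principle to $Q(x,y)$.

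Shifting all sites by $q$ moves $\theta$ by at most $4R$. Hence Lemma~\ref{lem:remez} gives $\phi(x+q,y+q)\approx\phi(x,y)$, and \eqref{eq:split} gives $\psi(x+q,y+q)\approx\psi(x,y)$. Consequently
\[
\psi(x+q,y)-\psi(x,y)\approx\psi(x,y-q)-\psi(x,y).
\]
By \eqref{eq:split}, up to $o(\ell)$, the left side does not depend on $y$ and the right side does not depend on $x$. So with $\Lambda:=\psi(q,0)-\psi(0,0)$,
\begin{equation}\label{eq:floquet}
\psi(x+q,y)\approx\psi(x,y)+\Lambda,\qquad \psi(x,y+q)\approx\psi(x,y)-\Lambda .
\end{equation}

\emph{Step 2: growth over one period.} Fix an integer $J\ge1$. Apply Lemma~\ref{lem:LDT} to $A_{Jq}$, with $p=q$ and $\rho=r/T$. The $O(\ell^2)$ excluded discs do not cover $\cD_{r/2}$, so at some point of $\cG$ we have $\log\|A_{Jq}\|\ge J\Lambda_0-Cq-o(\ell)$. On the other hand, by \eqref{eq:Q}, \eqref{eq:crude} and \eqref{eq:floquet}, on $\cG$ we have
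\[
\log\|A_{Jq}\|\lessapprox\max\big(\psi(Jq,0),\psi(0,Jq)\big)\lessapprox C_2\ell+J\max(\Lambda,0).
\]
The constants $C,C_2$ do not depend on $J$, and $J$ is arbitrary. In view of \eqref{eq:Lambda0}, we conclude that
\begin{equation}\label{eq:Lambda}
\Lambda\ge\Lambda_0-o(\ell).
\end{equation}

\emph{Step 3: the bound $r^{-m-o(1)}$.} Let $\Gamma$ be the maximum of $\psi(x,y)$ over $0\le x<q$, $x\le y\le x+q$. At a maximizing pair, \eqref{eq:psiphi} and \eqref{eq:floquet} give
\[
\Gamma+\Lambda\approx\psi(x+q,y)\lessapprox\max\big(\phi(y,x+q),\psi(y,x+q)\big)\lessapprox\max(Lq,\Gamma).
\]
Since $\Lambda\ge c\ell$, this forces $\Gamma\lessapprox Lq-\Lambda\lessapprox m\ell$. By \eqref{eq:floquet},
\begin{equation}\label{eq:almost}
\psi(x,y)\lessapprox m\ell\quad(x\le y),\qquad \psi(x,y)\lessapprox m\ell-\Lambda\quad(x+q\le y).
\end{equation}

\emph{Step 4: the local model.} We now use the hypothesis, which implies $\psi(0,n)\ge m\ell$. By \eqref{eq:almost}, $n<q$. By \eqref{eq:floquet} and \eqref{eq:Lambda}, $Lq\lessapprox\psi(q,n)$, whereas $\psi(n,q)\lessapprox m\ell=Lq-\Lambda_0$. So \eqref{eq:psiphi} shows that
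\[
\phi(n-q,0)\approx\phi(n,q)\approx Lq .
\]
Put $a=n-q$ and $b=q$. Choose $\theta_*\in\cD_{r/2}$ outside the exceptional discs of $A_{[a,0]}$ and $A_{[n,b]}$. Choose a unit column $v$ and a unit row $w$ which realize the norms of $A_{[a,0]}(\theta_*)$ and $A_{[n,b]}(\theta_*)$, respectively. Set
\[
f=wA_{[a,b]}v,\qquad F_0=A_{[a,0]}\,vw\,A_{[n,b]} .
\]
Then $\log\|F_0(\theta_*)\|\approx2Lq$. By \eqref{eq:Q} and \eqref{eq:almost}, on $\cG$ the matrices $A_{[a,0]}$, $A_{[n,b]}$, $A_{[a,b]}$ differ from $u_0s_a$, $u_bs_n$, $u_bs_a$ by at most $e^{m\ell+o(\ell)}$. The first two have norm at most $e^{Lq+o(\ell)}$, and $\|F\|\le e^{m\ell+o(\ell)}$. Comparing both $fF$ and $F_0$ with $(wu_b)(s_av)F$, we obtain
\begin{equation}\label{eq:err}
\|fF-F_0\|\le e^{Lq+m\ell+o(\ell)}=e^{2Lq-\Lambda_0+o(\ell)}\quad\text{on }\cG .
\end{equation}
At $\theta_*$ this gives $|f(\theta_*)|\ge e^{2Lq-m\ell-o(\ell)}$. Together with \eqref{eq:err} and \eqref{eq:Lambda0}, this proves \eqref{eq:goal2}.

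Finally, $\|f\|_{1/T}\le e^{2Lq+o(\ell)}$ by \eqref{eq:upper2}. Jensen's formula on the disc of radius $1/(2T)$ about $\theta_*$ bounds the number of zeros of $f$ in $\cD_{2R}$ by
\[
\frac{m\ell+o(\ell)}{\log(1/(6RT))}=m+o(1).
\]
This number is an integer, so \eqref{eq:goal1} holds.
\end{proof}

\section{H\"older continuity for cocycles}\label{sec:cocycle}

\subsection{Proof of Theorem~\ref{thm:green}}
For $A\in\cU$ and $t>0$, let
\[
\mathcal M(t)=\max\Big(1,\ \sup\big\{\varrho(\theta)^m\|Q(\theta;0,n)\|:\ n\ge0,\ |\im\theta|\le\eps_0,\ \varrho(\theta)\ge t\big\}\Big).
\]
In the notation of Section~\ref{sec:local}, we claim that for $\cU$ and $r$ small, and for all $n\ge0$,
\begin{equation}\label{eq:step}
r^m\|Q(\theta_0;0,n)\|\le(1+C/T)\,\mathcal M(er).
\end{equation}
This implies $\mathcal M(e^{-j-1})\le(1+Ce^{-\sqrt j})\mathcal M(e^{-j})$ for all $j$ beyond some $j_0$, and the product of these factors converges. After shrinking $\cU$, the condition $\varrho(\theta)\ge e^{-j_0}$ implies $|\im\theta|\ge e^{-j_0}/2$. Since $A^0$ is dominated on these lines, $\mathcal M(e^{-j_0})$ is bounded uniformly for $A$ near $A^0$. So the theorem follows from \eqref{eq:step}.

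To prove \eqref{eq:step}, we may assume that $F=Q(0,n)$ satisfies $\|F(\theta_0)\|\ge r^{-m}$. Let $P$ and $\widetilde F$ be as in Proposition~\ref{prop:model}, and write $\mathcal M=\mathcal M(er)$. At the points of $\partial\cD_R$ where $\varrho\ge er$, we have $\|\widetilde F\|\le1+\mathcal M(3R/\varrho)^m$. The remaining points form a fraction $O(\sqrt{r/R})=O(1/T)$ of the circle, and there $\|\widetilde F\|\le e^{C\ell}$. Hence $\log^+(\|\widetilde F\|/\mathcal M)$ has bounded mean over $\partial\cD_R$. By subharmonicity and Cauchy's estimate,
\begin{equation}\label{eq:lip}
\|\widetilde F\|_{R/2}\le C\mathcal M,\qquad \|\widetilde F'\|_{R/4}\le C\mathcal M/R .
\end{equation}

Let $r'=(1-1/T)r$. The disc $\cD_{r'}$ lies in $\cG$, and $F$ is holomorphic on it. Averaging $\log\|F\|$ over its boundary, we find
\begin{equation}\label{eq:mean}
\|F(\theta_0)\|\le\big(\|\widetilde F\|_r+e^{-c\ell}\big)\prod_{P(\zeta)=0}\frac1{\max(r',|\zeta-\theta_0|)} .
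\end{equation}
If $P$ has a zero outside $\cD_{rT}$, then \eqref{eq:lip} and \eqref{eq:mean} give $r^m\|F(\theta_0)\|\le C\mathcal M/T$, and we are done.

Suppose that all zeros of $P$ lie in $\cD_{rT}$. The set $\cE(A)$ has at most $m$ points. So for one of the $m+1$ values $t=rT^2,rT^4,\dots,rT^{2m+2}$, no point of $\cE(A)$ has its distance to $\im\theta_0$ in $[t/T,2t]$. The point $\theta_1=\theta_0+it$ then satisfies
\[
\varrho(\theta_1)\ge(1-1/T)t\ge er,\qquad |P(\theta_1)|\le(1+1/T)^mt^m .
\]
Therefore $\|\widetilde F(\theta_1)\|\le(1+C/T)\mathcal M$. As $t/R\le1/T$, the second bound in \eqref{eq:lip} gives $\|\widetilde F\|_r\le(1+C/T)\mathcal M$. Inserting this in \eqref{eq:mean} proves \eqref{eq:step}.\qed

\subsection{Proof of Theorem~\ref{thm:cocycle}}
For small $\sigma>0$, the cocycle $e^{-\sigma}A^0$ also satisfies \eqref{eq:norm}, and we may use the same $\eps_0$ for it. Replacing $A$ by $e^{-\sigma}A$ multiplies $Q(0,n)$ by $e^{\sigma n}$. So Theorem~\ref{thm:green} and \eqref{eq:Q} show that the kernel \eqref{eq:G} obeys
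\begin{equation}\label{eq:Gbound}
\|G(\theta;x,y)\|\le C\varrho(\theta)^{-m}e^{-\sigma|x-y|}\qquad(A\in\cU,\ |\im\theta|\le\eps_0).
\end{equation}

Let $A,A'\in\cU$ and $\eta=\|A-A'\|$. For $0\le t\le1$ put $A^t=A+t(A'-A)$, and let $\cT_t$ be the corresponding operator. Fix $|\eps|\le\eps_0$ with
\begin{equation}\label{eq:far}
\dist(\eps,\cE(A))>C_3\eta^{1/m},
\end{equation}
where $C_3$ is a large constant. We claim that every $A^t$ is dominated on the line $\im\theta=\eps$.

Consider the shift-covariant kernels $X(\theta;x,y)$ which are continuous on this line and have finite norm $\sum_je^{\sigma|j|/2}\sup_\theta\|X(\theta;0,j)\|$. They form a Banach algebra. By \eqref{eq:Gbound}, \eqref{eq:far} and a Neumann series, $\cT_t$ has an inverse $G_t$ in this algebra, which depends continuously on $t\in[0,1]$. When $A^t$ is dominated, $G_t$ is given by \eqref{eq:G}. In that case $\Pi_t=I-G_t(0,0)$ is an invariant rank one projection, and for $n\ge1$,
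\[
A^t_n(I-\Pi_t)=G_t(n,0),\qquad \Pi_tG_t(0,n)=G_t(0,n),\qquad -A_n^tG_t(0,n)=\Pi_t(\cdot+n\omega).
\]
These properties pass to limits in $t$. They imply that $A^t$ contracts $\ker\Pi_t$ and expands the range of $\Pi_t$ exponentially. Hence the set of $t$ for which $A^t$ is dominated is closed. It is also open and contains $0$, so the claim follows.

The slope $\partial_\eps L_{1,\eps}(A^t)\in2\pi\Z$ is then locally constant in $t$. So $L_{1,\eps}(A)$ and $L_{1,\eps}(A')$ have the same slope wherever \eqref{eq:far} holds. The other $\eps\in[0,\eps_0]$ form a set of measure at most $2mC_3\eta^{1/m}$, and there the slopes differ by at most $2\pi m$. Integrating from $0$ to $\eps_0$,
\[
|L_1(A)-L_1(A')|\le|L_{1,\eps_0}(A)-L_{1,\eps_0}(A')|+C\eta^{1/m}.
\]
The first term on the right is $O(\eta)$, because $A^0$ is dominated on the line $\im\theta=\eps_0$.\qed

\section{H\"older continuity in the block-valued case}\label{sec:block}

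We apply Theorem~\ref{thm:cocycle} to
\[
\cA_E:=\det B\cdot\wed^dM_E,\qquad E\in\C .
\]
The product of $\det B$ with any minor of $B^{-1}$ is a polynomial in the entries of $B$. So by \eqref{eq:M}, $\cA_E$ is analytic on $\T_\delta$, even where $\det B$ vanishes, and it is a polynomial in $E$. Clearly $L_{1,\eps}(\cA_E)=\cL(E,\eps)$. We write $M_{n,E}$ and $\cA_{n,E}$ for the $n$-step products.

Let $E\in\R$ and $\Omega=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$. From \eqref{eq:M} we read off
\[
M_E(\bar\theta)^*\Omega M_E(\theta)=\Omega,\qquad \det M_E=\det B^{(*)}/\det B .
\]
The first identity gives $L_{d+1}(E)=-L_d(E)$, so that $L_1(\cA_E)-L_2(\cA_E)=2L_d(E)$. Every invertible $2d\times2d$ matrix satisfies $\|\wed^dM^{-1}\|=\|\wed^dM\|/|\det M|$. The two identities therefore also give $\|\cA_{n,E}(\bar\theta)\|=\|\cA_{n,E}(\theta)\|$, and $\cL(E,\eps)$ is even in $\eps$.

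Thus $A^0=\cA_{E_0}$ has $m=2\kappa$, and \eqref{eq:hyp} is precisely the hypothesis of Theorem~\ref{thm:cocycle}. We conclude that
\begin{equation}\label{eq:holderL}
|\cL(E,0)-\cL(E',0)|\le C|E-E'|^{\frac1{2\kappa}}\qquad\text{for all complex }E,E'\text{ near }E_0 .
\end{equation}
This proves the assertion about $L^d$. To pass to $\cN$ we use the Thouless formula. We include a proof because $B$ may be singular.

\begin{lemma}\label{lem:thouless}
If $\im E\ne0$, then $\cL(E,0)=d\int\log|E-E'|\,d\cN(E')$.
\end{lemma}

\begin{proof}
Take $\theta\in\T$ such that all $B_j(\theta)$ are invertible. Let $P_n$ be the upper left $d\times d$ block of $M_{n,E}(\theta)$, and let $H_n=H_{\omega,\theta}|_{[0,n-1]}$. Block Gaussian elimination gives $\det(E-H_n)=\det P_n\prod_{j=0}^{n-1}\det B_j$.

A solution of $H_{\omega,\theta}\Phi=E\Phi$ satisfies $(E-H_n)\Phi=\delta_0B_0^{(*)}\Phi_{-1}+\delta_{n-1}B_n\Phi_n$ on $[0,n-1]$. Hence the graph $\{(\Psi_0,\Psi_n)\}$ of $M_{n,E}$ is also the graph of a linear map
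\[
(\Phi_{-1},B_n\Phi_n)\mapsto(B_0\Phi_0,\Phi_{n-1})
\]
of norm at most $C/|\im E|$. The Pl\"ucker coordinates of this graph are, up to sign, the minors of $M_{n,E}$. The one belonging to the variables $(\Phi_{-1},B_n\Phi_n)$ is $\pm\det P_n$, and the ratio of any other to it is a minor of the above map. So $|\det P_n|\le\|\wed^dM_{n,E}\|\le C_E|\det P_n|$, that is,
\[
\log\|\cA_{n,E}(\theta)\|=\log|\det(E-H_n)|+O_E(1).
\]
Divide by $n$, integrate in $\theta$, and let $n\to\infty$.
\end{proof}

For real $E$ near $E_0$ and small $\eta>0$, Lemma~\ref{lem:thouless} and \eqref{eq:holderL} yield
\[
\frac d2\log\frac52\int_{[E-\eta,E+\eta]}d\cN\le\frac d2\int\log\frac{(E-E')^2+4\eta^2}{(E-E')^2+\eta^2}\,d\cN(E')=\cL(E+2i\eta,0)-\cL(E+i\eta,0)\le C\eta^{\frac1{2\kappa}} .
\]
This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Optimality of the threshold: proof of Theorem~\ref{thm:amo}}\label{sec:amo}

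We use two known facts about the almost Mathieu operator. The first is Aubry duality, $\cN_\lambda(E)=\cN_{1/\lambda}(E/\lambda)$, see \cite{AS}. The second is the formula \cite[Appendix A]{Av2}
\begin{equation}\label{eq:avila}
L_{1,\eps}(M_E)=\max(0,\log\lambda+2\pi|\eps|)\qquad\text{for $E$ in the spectrum.}
\end{equation}
For $\lambda>1$ it gives $L_1=\log\lambda$ and $\kappa=1$ on the spectrum. So part (1) follows from Theorem~\ref{thm:main}, compactness and duality.

For part (2) we may assume that $\lambda=e^{-\mu}$ with $0\le\mu<2\beta$. Let $E$ be the top of the spectrum. As in \cite{ALSZ}, the obstruction is a long, weakly hyperbolic stretch of the $q$-step cocycle near a band edge. We find it by positivity and convexity, without comparing with a periodic operator.

Fix $\mu/2<b_1<b_2<b_3<\beta$. Let $q\to\infty$ along denominators such that $q\omega\equiv h\pmod1$ with $|h|\le e^{-b_3q}$. Put $\eps_*=\mu/(2\pi)$ and $M_n=M_{n,E}$. By \eqref{eq:avila} and the uniform upper bound,
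\begin{equation}\label{eq:sub}
\|M_n(\theta)\|\le e^{o(q)}\qquad(0\le n\le2q,\ |\im\theta|\le\eps_*).
\end{equation}

\subsection{An effective equation}
Let $D_n(\theta)=\det(E-H_{\omega,\theta}|_{[1,n-1]})$, with $D_0=0$ and $D_1=1$. This sequence solves the eigenvalue equation, and $D_n=-(M_n)_{12}$. For real $\theta$ and $n\ge1$ we have $D_n>0$, by strict interlacing of eigenvalues. The equation then shows that $D_{q-1}\le CD_q$. Since $\|M_{q-1}^{-1}\|=\|M_{q-1}\|$, the vector $(D_q,D_{q-1})$ has length at least $e^{-o(q)}$. Hence
\begin{equation}\label{eq:Dq}
e^{-o(q)}\le D_q\le e^{o(q)}\quad\text{on }\T .
\end{equation}

Every solution $\Phi$ of $H_{\omega,\theta}\Phi=E\Phi$, $\theta\in\T$, satisfies
\[
D_q(\theta-h)\Phi_q+D_q(\theta)\Phi_{-q}=D_{2q}(\theta-h)\Phi_0 ,
\]
as one checks on the two solutions vanishing at $-q$ and at $0$. Define
\[
p(\theta)=D_{2q}(\theta-h)-D_q(\theta)-D_q(\theta-h),
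\]
a real trigonometric polynomial of degree less than $2q$. Set
\[
\theta_j=\theta+jh,\qquad \varphi_j=D_{jq}(\theta),\qquad a_j=1/D_q(\theta_j),\qquad U_j=a_ja_{j-1}p(\theta_j).
\]
Then $\varphi_0=0$, and for $j\ge1$ we have $\varphi_j>0$ and
\begin{equation}\label{eq:eff}
a_j(\varphi_{j+1}-\varphi_j)-a_{j-1}(\varphi_j-\varphi_{j-1})=U_j\varphi_j .
\end{equation}

\begin{lemma}\label{lem:p}
$\max_\T|p|\ge e^{-\mu q-o(q)}$.
\end{lemma}

\begin{proof}
We have $D_{2q}(\theta-h)=-(M_q(\theta)M_q(\theta-h))_{12}$, and $(M^2)_{12}=M_{12}\tr M$ for any $2\times2$ matrix $M$. Telescoping with \eqref{eq:sub}, we get
\[
p=D_q\cdot(\tr M_q-2)+O(e^{-b_3q+o(q)})\qquad\text{for }|\im\theta|\le\eps_* .
\]
Consider the line $\im\theta=\eps_*/2$. The mean of $\log|D_q|$ over a horizontal line is an even convex function of the height, so on our line it is at least $-o(q)$, by \eqref{eq:Dq}. The extreme Fourier coefficients of $\tr M_q-2$ have frequency $\pm q$ and modulus $\lambda^q$. By Jensen's formula, the mean of $\log|\tr M_q-2|$ on our line is at least $q(\log\lambda+\pi\eps_*)=-\mu q/2$. Since $b_3>\mu/2$, the maximum of $|p|$ on this line is at least $e^{-\mu q/2-o(q)}$.

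On the line $\im\theta=\eps_*$ we have $|p|\le e^{o(q)}$. The lemma now follows from the three lines theorem.
\end{proof}

\subsection{Growth of the determinant}
Let $J=\lceil e^{b_2q}\rceil$ and $k=\lceil e^{b_1q}\rceil$. By Bernstein's inequality, $|p|\ge\frac12\max_\T|p|$ on an interval of length at least $c/q$. Let $I$ be its middle half, and let $\theta\in I$. As $J|h|=o(1/q)$, the points $\theta_0,\dots,\theta_J$ stay in the larger interval. So $U_1,\dots,U_J$ all have the same sign. By Lemma~\ref{lem:p}, \eqref{eq:Dq} and $2b_1>\mu$,
\begin{equation}\label{eq:large}
k^2\min_j|U_j|\big/\max_ja_j\to\infty .
\end{equation}

The sign is positive. Indeed, for real $\chi$ supported in $[2,J-1]$, equation \eqref{eq:eff} gives
\[
\sum_ja_j(\chi_{j+1}-\chi_j)^2+\sum_jU_j\chi_j^2=\sum_{j\ge1}a_j\varphi_j\varphi_{j+1}\Big(\frac{\chi_{j+1}}{\varphi_{j+1}}-\frac{\chi_j}{\varphi_j}\Big)^2\ge0 .
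\]
If the $U_j$ were negative, a tent function of height $k$ and slopes $\pm1$ would violate this, by \eqref{eq:large}.

It follows from \eqref{eq:eff} that $\varphi_j$ increases for $j\le J$, and that $a_{j+i}(\varphi_{j+i+1}-\varphi_{j+i})\ge i\,\varphi_j\min U$ for $j+i\le J$. Summing over $0\le i<k$ and using \eqref{eq:large}, we get $\varphi_{j+k}\ge e\varphi_j$ for $1\le j\le J-k$. Since $\varphi_1\ge e^{-o(q)}$, the length $n=Jq$ satisfies
\begin{equation}\label{eq:huge}
\log D_n(\theta)\ge e^{cq}\quad(\theta\in I),\qquad \log n=O(q).
\end{equation}

\subsection{Conclusion}
Suppose that $\cN(E)-\cN(E-t)\le Ct^\alpha$ for all $t>0$ and some $0<\alpha<1$. By the scalar Thouless formula \cite{AS} and \eqref{eq:avila}, $\int\log(E-E')\,d\cN(E')=0$. An integration by parts then gives, for $\eta>0$,
\[
\int\log(E+\eta-E')\,d\cN(E')=\int\log\Big(1+\frac\eta{E-E'}\Big)\,d\cN(E')\le C\eta^\alpha .
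\]
Take $\eta=n^{-1/\alpha}$ and $\Delta(\theta)=\det(E+\eta-H_{\omega,\theta}|_{[1,n-1]})$. The $\theta$-average of the eigenvalue counting function of $H_{\omega,\theta}|_{[1,n-1]}$ differs from $(n-1)\cN$ by at most $2$. To see this, cut a long interval into pieces of length $n-1$, and note that each cut has rank two. Hence
\[
\int_\T\log\Delta\le Cn\eta^\alpha+C\log(1/\eta)=O(q).
\]
On the other hand, $\Delta\ge\eta$ on $\T$, because $1/\Delta$ is the modulus of a corner entry of the resolvent. Also $\Delta\ge D_n$. So \eqref{eq:huge} gives $\int_\T\log\Delta\ge|I|e^{cq}-O(q)$ with $|I|\ge c/q$. This is a contradiction, and part (2) is proved.

It remains to prove the last assertion of Theorem~\ref{thm:amo}, with $k,\mu,b$ as given there. Consecutive denominators are coprime. So one partial quotient in $[1,k]$ makes the next denominator coprime to $k$, and a second one makes the following denominator $q$ divisible by $k$. Choose the next partial quotient to be $\lceil e^{bq}\rceil$, and repeat. The resulting $\omega$ has $\beta(\omega)=b$. Since $\|(q/k)\,k\omega\|_\T\le e^{-kb(q/k)}$ for infinitely many such $q$, we also have $\beta(k\omega)\ge kb$.

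The potential $V(\theta)=2e^\mu\cos2\pi k\theta$ with frequency $\omega$ defines the almost Mathieu operator with frequency $k\omega$. By \eqref{eq:avila}, it has $L_1=\mu$ and $\kappa=k$ on the spectrum. Since $\mu<2\beta(k\omega)$, part (2) applies.\qed

\end{document}
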